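\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\eb{\varepsilon}
\def\Dt{\partial_t}
\def\Ree{\operatorname{Re}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cX{\mathcal X}
\def\cB{\mathcal B}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\title[Inertial manifolds and Navier--Stokes equations]{Inertial manifolds for the 2D Navier--Stokes equations: a counterexample with a steady force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the Navier--Stokes equations on the square torus with a time-independent force and with the mean velocity ranging over a ball. For every $r$ we construct a shear force of class $C^r$ for which the global attractor lies in no finite-dimensional locally invariant $C^1$-manifold. In particular, there is no $C^1$ inertial manifold, normally hyperbolic or not. The ball may be taken arbitrarily small relative to the laminar velocity. The problem on a single level of the mean velocity is not settled here.
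\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the existence of inertial manifolds (IMs) for the Navier--Stokes system
\begin{equation}\label{NS}
\Dt u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0,\qquad (x,y)\in(\R/2\pi\Z)^2,
\end{equation}
where the force $f$ has zero mean and does not depend on time. Let $\Phi$ be the space of solenoidal fields of class $H^1$. The mean velocity $\langle u\rangle$ is conserved. On each set $\Phi_R:=\{u\in\Phi:|\langle u\rangle|\le R\}$ the solution semigroup has a global attractor $\mathcal A_R$, which is the union of all complete bounded trajectories, see \cite{Tem}. An IM is a finite-dimensional invariant manifold which contains the attractor and attracts all solutions exponentially. One is allowed to modify the equation outside a neighbourhood of the attractor.

The classical construction \cite{FST} needs large gaps between the eigenvalues $\lambda_N$ of the linear part. If the nonlinearity loses one derivative, the difference $\lambda_{N+1}^{1/2}-\lambda_N^{1/2}$ has to exceed its Lipschitz constant. For \eqref{NS} this difference tends to zero. Kwak \cite{Kw} tried to get around this by embedding \eqref{NS} into a larger system, but the argument has a gap, see \cite{KZ3}. IMs have been obtained for regularized models, see \cite{Guo,Zel}, and for several classes of one-dimensional equations \cite{KZ1,KZ2,Kuk}. Kostianko and Zelik \cite{KZ2} single out the Navier--Stokes case as the main open problem of the theory. As a model for it they study 1D reaction-diffusion-advection systems, and they show that with periodic boundary conditions such a system may have no IM.

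Several ways of ruling out an IM are known. Normally hyperbolic manifolds are excluded by multiplicities of eigenvalues at equilibria \cite{MSS}. General $C^1$-manifolds are excluded by a parity count at two equilibria \cite{Rom,EKZ}; see \cite{MSM} for a different argument for damped wave equations. Lipschitz manifolds are excluded by periodic orbits attracting faster than exponentially \cite{EKZ,KZ2}. All these examples depend on a tailor-made nonlinearity, whereas in \eqref{NS} only the force is at our disposal.

We call a submanifold of $\Phi$ \emph{locally invariant} if every trajectory starting on it stays on it for some positive time. The part of an IM lying in the open set where the equation is unmodified has this property. Our main result is as follows.

\begin{theorem}\label{main}
Let $\nu>0$, $r\in\mathbb N$ and $\delta>0$. There is a force $f=(F(y),0)$ of class $C^r$ with zero mean and with the following property. Let $U_0$ be the zero mean solution of $-\nu U_0''=F$ and let $R\ge\delta\max|U_0|$. Then the attractor $\mathcal A_R$ of \eqref{NS} is not contained in any finite-dimensional locally invariant $C^1$-submanifold of $\Phi$. In particular, \eqref{NS} has no $C^1$-smooth IM on $\Phi_R$.
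\end{theorem}

We assume nothing about normal hyperbolicity, the rate of attraction, a graph structure or symmetries of the manifold. After rescaling, the force is a small perturbation of the Kolmogorov force $\sqrt3\sin y$.

The scope of the theorem should be stated clearly. We work on a union of levels of the conserved quantity, as is done for the Cahn--Hilliard equation in \cite{Tem}, and the proof needs this. For \eqref{NS} it is customary to fix $\langle u\rangle=0$. We do not exclude an IM on a single level. We show that such manifolds cannot fit together into a $C^1$-family. Manifolds which are only Lipschitz are not covered either.

Let us describe the mechanism. A shear force has a family of laminar equilibria, parametrized by the mean velocity. Along this family the tangent spaces of an invariant manifold select finitely many eigenvalues of the linearization, including the unstable ones. We prove two rules which force further eigenvalues to be selected. First, if $\lambda_1<0<\lambda_2$ are selected and $\lambda_1+\lambda_2$ is an eigenvalue coupled to them by the quadratic term, then it is selected too. This is the resonance from Hartman's example of a saddle with no $C^1$-linearization \cite{Har}. Secondly, selection propagates along curves of real eigenvalues, even through their folds. The first rule changes the wave number but only leads to slower modes. The second one lets a selected mode become faster. Alternating the two, we reach arbitrarily large wave numbers. An infinite chain of resonances at one equilibrium was used by Sell to exclude $C^2$-manifolds for an abstract equation, see \cite{CLS}. His resonances involve only stable modes and do not obstruct $C^1$-smoothness.

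Section \ref{s2} introduces the spectral problem and proves its generic properties by methods of control theory. The two rules are established in Section \ref{s3}. The real spectrum is described at high frequencies in Section \ref{s4} and for the Kolmogorov flow in Section \ref{s5}. The chain is built in Section \ref{s6}, and Section \ref{s7} discusses what remains open.

\section{Spectral problem: generic profiles}\label{s2}

Up to the end of Section \ref{s6} we take $\nu=1$ and work on the torus $(\R/2\pi L\Z)^2$. The integer $L$ is chosen last. The change $u\mapsto\nu Lu(\nu L^2t,Lx,Ly)$ then leads back to \eqref{NS} and preserves ratios of velocities.

Fix an even $r\ge2$ and an odd $\Lambda$, and put $\ell:=\pi\Lambda$. The number $L$ will be a multiple of $\Lambda$. Let $\cX$ be the Fr\'echet space of real $F\in C^{r-1}(\R)$ with $F(y+\ell)=-F(y)$ and $F|_{[0,\ell]}\in C^\infty[0,\ell]$. Let $\cX_{odd}$ be its subspace of odd functions, and let $\jmath(F)$ be the jump of $F^{(r)}$ at $0$. Since $r$ is arbitrary, it suffices to find the force in $\cX$. The laminar equilibria are
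$$
u_{v,c}:=(v+U(y),c),\qquad cU'-U''=F,\qquad U(y+\ell)=-U(y),\qquad U=U_c .
$$
Let $\cL_c$ be the linearization at $u_{0,c}$, and let $\cL_{k,c}$ be its restriction to the space $H_k$ of complex fields proportional to $e^{ikx}$, $k\in\Z/L$. At $u_{v,c}$ the corresponding operator is $\cL_{k,c}-ikv$. On $H_0$ the eigenvalues are $-j^2-icj$, $j\in\Z/L$, and there are no Jordan blocks. For $k\ne0$ the stream function $\phi(y)e^{ikx}$ of an eigenvector solves the Orr--Sommerfeld equation
\begin{equation}\label{OS}
(\lambda+c\partial_y+ikU-\Delta_k)\Delta_k\phi-ikU''\phi=0,\qquad \Delta_k:=\partial_y^2-k^2.
\end{equation}
Since $U\phi''-U''\phi=2(U\phi')'-(U\phi)''$, it is equivalent to $Y'=(A+UB)Y$, where $Y_1=\phi$ and
\begin{equation}\label{AB}
A=\begin{pmatrix}0&1&0&0\\2k^2+\lambda&c&1&0\\-ck^2&0&0&1\\-k^2(k^2+\lambda)&0&0&0\end{pmatrix},\qquad
B=ik\begin{pmatrix}0&0&0&0\\-1&0&0&0\\0&2&0&0\\-k^2&0&0&0\end{pmatrix}.
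\end{equation}
Let $M=M(k,c,\lambda)$ be the map $Y(0)\mapsto Y(\ell)$, so that $\det M=e^{c\ell}$. The monodromy over $[0,2\ell]$ is $\widehat M(\lambda)=\overline{M(\bar\lambda)}M(\lambda)$. The eigenvalues of $\cL_{k,c}$, with algebraic multiplicities, are the zeros of the functions $\det(\widehat M-\omega)$, $\omega^{L/\Lambda}=1$.

The antilinear involution $J\phi(y):=\overline{\phi(y+\ell)}$ of $2\ell$-periodic functions commutes with $\cL_{k,c}$. For real $\lambda$ the solutions with $J\phi=\phi$ are given by the $\R$-linear equation
\begin{equation}\label{real}
MY=\bar Y .
\end{equation}
Its determinant is the real function $D(k,c,\lambda):=\det(\widehat M-1)$. For any real $k\ne0$ we set
$$
\Sigma_k:=\{(c,\lambda)\in\R^2:\ D(k,c,\lambda)=0\}=\Sigma_{-k}.
$$
A \emph{spectral curve} is a connected subset of $\Sigma_k$ on which $\nabla_{c,\lambda}D\ne0$. If $F$ is odd, the substitution $\phi(y)\mapsto\overline{\phi(-y)}$ shows that $\Sigma_k$ is symmetric under $c\mapsto-c$.

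Write the equation for $w=u-u_{0,c}$ as $\Dt w=\cL_cw+N(w,w)$ with a symmetric bilinear $N$. On modes with wave numbers $k_1,k_2$ the curl of $N$ is, up to a constant factor and the factor $e^{ik_3x}$, $k_3:=k_1+k_2$,
\begin{multline}\label{source}
k_1\phi_1\Delta_{k_2}\phi_2'-k_2\phi_1'\Delta_{k_2}\phi_2+k_2\phi_2\Delta_{k_1}\phi_1'-k_1\phi_2'\Delta_{k_1}\phi_1\\
=(k_1\phi_1\phi_2'+k_2\phi_1'\phi_2)''-2k_3(\phi_1'\phi_2')'+(k_1^2-k_2^2)(k_1\phi_1\phi_2'-k_2\phi_1'\phi_2).
\end{multline}
Hence \eqref{OS} with this right-hand side becomes
\begin{equation}\label{forced}
(Y^3)'=(A_3+UB_3)Y^3+S(Y^1,Y^2),
\end{equation}
where the bilinear map $S$ has real constant coefficients. If $Y^1,Y^2$ solve their homogeneous systems, then $Y^3(\ell)=M_3Y^3(0)+Q(Y^1(0),Y^2(0))$ with a bilinear $Q$.

A finite collection of pairs $(k_j,\lambda_j)\in(\R\setminus0)\times\C$ is called \emph{independent} if the pairs $(k_j,\lambda_j)$ and $(-k_j,\bar\lambda_j)$ are all distinct. Its \emph{data}, for given $c$, are the $2$-jets in $\lambda$ of $M(k_j,c,\lambda)$ at $\lambda_j$. If $c\ne0$ and $(k_3,\lambda_3)=(k_1,\lambda_1)+(k_2,\lambda_2)$, we also include $Q$. The data are the value at $y=\ell$ of the solution of a system $\Psi'=(\mathbf A+U\mathbf B)\Psi$, $\Psi(0)=1$, in a Lie group. The traceless part of its Lie algebra is
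$$
\mathfrak g:=\Big(\bigoplus\nolimits_j\mathfrak{sl}_4(\C[t]/t^3)\Big)\ltimes\operatorname{Hom}(\C^4\otimes\C^4,\C^4),
$$
where the last factor is present only together with $Q$.

\begin{lemma}\label{Lie}
For an independent collection, the smallest real subspace $\mathfrak h$ which contains $\mathbf B$ and is invariant under $\ad\mathbf A$ and $\ad\mathbf B$ equals $\mathfrak g$.
\end{lemma}
\begin{proof}
The space $\mathfrak h$ is a subalgebra of $\mathfrak g$. Complexification adds the conjugate systems, with parameters $(-k_j,\bar\lambda_j)$. So we may argue over $\C$, with distinct pairs.

{\it Step 1. One pair, no jets.} The matrix $(ik)^{-1}[B,A]$ is lower triangular with diagonal $(1,-3,2,0)$. Diagonalize it by a lower unipotent conjugation. Then $A$ is still $E_{12}+E_{23}+E_{34}$ plus a lower triangular matrix, and $B$ keeps its subdiagonal. The matrix units $E_{12},E_{23},E_{34}$ and $E_{ij}$, $i>j$, are eigenvectors of $\ad[B,A]$ with nine distinct non-zero eigenvalues. Hence $\mathfrak h$ contains each of them which occurs in $A$ or $B$, in particular $E_{12},E_{23},E_{34},E_{21},E_{32}$. Some $E_{4j}$, $j<4$, occurs as well, since otherwise $A$ and $B$ would have a common left eigenvector $z$. But in \eqref{AB} the equation $zB=0$ gives $z_3=0$ and $z_2=-k^2z_4$, and then $zA=\mu z$ gives $z=0$. These units generate $\mathfrak{sl}_4$.

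{\it Step 2. Several pairs.} Suppose that $\mathfrak h$ does not project onto $\mathfrak s:=\bigoplus\mathfrak{sl}_4$. By Goursat's lemma, two factors are then related by an isomorphism which matches the matrices $B$ and the traceless parts of $A$. Isomorphisms preserve the Killing form. This is impossible, since $\tr A=c$, $\tr AB=ik$ and $\tr A^2=c^2+4k^2+2\lambda$.

{\it Step 3. The radical.} Modulo $t^2$ the radical of $\mathfrak g$ is abelian. It is a sum of pairwise non-isomorphic irreducible $\mathfrak s$-modules. Suppose that $\mathfrak h$ misses one of them, $V$. Then its image in $\mathfrak s\ltimes V$ is the graph of a cocycle. By Whitehead's lemma, a conjugation by an element of $V$ turns this image into $\mathfrak s$. As $\mathbf A$ normalizes it, the $V$-components of both $\mathbf A$ and $\mathbf B$ then vanish.

For $V=t\,\mathfrak{sl}_4$ this contradicts $\partial_\lambda\tr A^2\ne0$. For $V=\operatorname{Hom}$ it means that \eqref{forced} has a solution $Y^3=T(Y^1,Y^2)$ with a constant bilinear $T$, for every complex constant $U$. Since $c\ne0$, there is $d\ne0$ with
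$$
(d^2-cd-\lambda_1)/k_1=(d^2-cd-\lambda_3)/k_3 .
$$
Choose the sign so that $\mu:=d\pm k_1$ satisfies $\mu^2\ne k_1^2$. Choose $U$ so that both fractions equal $iU\pm(c-2d)$. Then $\phi_1=e^{\mu y}$, $\phi_2=e^{\pm k_2y}$ and $\phi_1\phi_2$ solve the three homogeneous equations \eqref{OS}. The first component of $T(Y^1,Y^2)$ is a multiple of $\phi_1\phi_2$, so \eqref{source} must vanish. But it equals $k_2d(\mu^2-k_1^2)\phi_1\phi_2\ne0$.

Finally, the terms of order $t^2$ are commutators of terms of order $t$.
\end{proof}

We call $F$ \emph{regular} if, for every $c$ and every independent collection, the map from $\cX$ to the data is at $F$ a submersion to the manifold defined by $\det M\equiv e^{c\ell}$. The next lemma adapts standard arguments of control theory, cf.\ \cite{SJ,Son}.

\begin{lemma}\label{reg}
Regular $F$ are dense in $\cX$ and in $\cX_{odd}$.
\end{lemma}
\begin{proof}
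Every $\delta U\in C_0^\infty(0,\ell)$ is produced by $\delta F=c\,\delta U'-\delta U''$, and
$$
\Psi(\ell)^{-1}\delta\Psi(\ell)=\int_0^\ell\delta U(y)\Ad(\Psi(y)^{-1})\mathbf B\,dy .
$$
So it is enough that the vectors $\Ad(\Psi(y)^{-1})\mathbf B$ span $\mathfrak g$ on some interval $I$. This is the condition $\Gamma_I\ne0$ for the corresponding Gram determinant.

For fixed parameters, $\Gamma_I$ is not identically zero as a function of $\delta U\in C_0^\infty(I)$. Indeed, among piecewise constant controls $U$ of duration less than $|I|$, take one with a span $V$ of maximal dimension. Appending a few short pieces with values $s_1,\dots,s_n$ does not enlarge $V$. Differentiating in their lengths, we see that a fixed conjugate of $V$ contains all vectors $\ad(\mathbf A+s_1\mathbf B)\cdots\ad(\mathbf A+s_n\mathbf B)\mathbf B$. By Lemma \ref{Lie}, $V=\mathfrak g$. It remains to approximate this control in $L^1$.

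Now regard $c$, the pairs and the Cauchy data $U(0),U'(0)$ as a point of an analytic manifold, of dimension $n$ say. Take disjoint intervals $I_0<\dots<I_n$ in $(0,\ell/2)$. The function $\Gamma_{I_j}$ is analytic and does not depend on $F$ to the right of $I_j$. Suppose that the common zeros of $\Gamma_{I_0},\dots,\Gamma_{I_{j-1}}$ are covered by countably many connected analytic submanifolds of codimension $j$. Pick a point on each. By Baire's theorem, a small change of $F$ in $I_j$ makes $\Gamma_{I_j}$ non-zero at all these points. This raises the codimension by one, and after $n+1$ steps no common zero is left. In $\cX_{odd}$ we extend the changes by symmetry. Absence of common zeros on a compact set of parameters is an open condition on $F$, so Baire's theorem handles all types of collections at once.
\end{proof}

\begin{proposition}\label{gen}
For all $F$ in a residual subset of $\cX$, called generic below, and for all $L$, the following hold.

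{\rm(G1)} For all real $k\ne0$, $c$, $\lambda$, the solutions of \eqref{real} form a space of real dimension at most one.

{\rm(G2)} Let $0\ne k\in\Z/L$ and $(c,\lambda)\in\Sigma_k$. Then $\lambda$ is a geometrically simple eigenvalue of $\cL_{k,c}$. Its algebraic multiplicity equals its order as a zero of $D$ and is at most two. If it is two, then the spectrum of $\cL_c$ on the line $\Ree z=\lambda$ consists only of this eigenvalue in $H_k$ and $H_{-k}$.

{\rm(G3)} Let $0\ne k_j\in\Z/L$ and $(c,\lambda_j)\in\Sigma_{k_j}$, where $\lambda_1<0<\lambda_2$ and $(k_3,\lambda_3)=(k_1,\lambda_1)+(k_2,\lambda_2)$. Then $\cL_c$ has no Jordan blocks. Moreover, for the eigenvectors $e_1\in H_{k_1}$, $e_2\in H_{k_2}$, the vector $N(e_1,e_2)$ is not in the range of $\cL_{k_3,c}-\lambda_3$.
\end{proposition}
\begin{proof}
By Lemma \ref{reg} and Sard's theorem, a semialgebraic condition on the data fails for a residual set of $F$ whenever its codimension exceeds the number of free real parameters. There are countably many rational wave numbers and roots of unity, so these are not counted as parameters.

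Let $\lambda$ be real. The images under $M$ of up to three $\C$-independent vectors can be varied freely. A solution of \eqref{real} depends on $7$ parameters and imposes $8$ equations, which gives codimension $1$. Two $\R$-independent solutions are $\C$-independent and give codimension $16-12=4$. Where the solution is unique up to a factor, $d_MD\ne0$. Hence a zero of $D$ of order at least $n$, $n\le3$, has codimension at least $n$. If $\widehat MY=\omega Y$ with $|\omega|=1\ne\omega$, then $MY=\bar Z$ and $MZ=\bar\omega\bar Y$ with $Y,Z$ independent. This has codimension $16-14=2$, and codimension $3$ together with $D=0$. In particular, a Jordan block has codimension at least $2$.

For non-real $\lambda$ the jets of $M(\lambda)$ and $M(\bar\lambda)$ are independent. So an eigenvalue has codimension $2$ and a Jordan block has codimension $4$.

We now compare codimensions with numbers of parameters. For (G1) we get $4>3$, and for the first part of (G2) we get $3>2$. A double zero together with another eigenvalue on its vertical line gives $3>2$ if that eigenvalue is real, and $4>3$ if it is not. If that eigenvalue belongs to $H_0$, then $\lambda=-j^2$ is fixed and we get $2>1$.

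The resonance in (G3) has codimension $3$ with $3$ parameters, so the case $c=0$ is excluded. A Jordan block at one of the three pairs gives $4>3$. At another real pair it gives $5>4$, and at a non-real pair $7>5$. If $N(e_1,e_2)$ is in the range, then averaging over shifts by $2\ell$ and symmetrizing by $J$ yields a solution of $M_3Y+Q(Y^1,Y^2)=\bar Y$. This is one more equation, on $Q$, and gives $4>3$.
\end{proof}

\section{Invariant manifolds: resonances and folds}\label{s3}

In this section $F$ is generic, $0<2c_0\le R$, and $\cM\supset\mathcal A_R$ is a finite-dimensional locally invariant $C^1$-manifold. For $|v|,|c|\le c_0$, let $E(v,c)$ be its complexified tangent space at $u_{v,c}$. This space is invariant under the linearized semigroup, so it is spanned by root vectors. It contains all unstable root vectors, because unstable manifolds lie in the attractor.

For fixed $c$ and all but countably many $v$, the operators $\cL_{k,c}-ikv$ have pairwise disjoint spectra. For such $v$, the space $E(v,c)$ is invariant under translations in $x$. By continuity this holds for $v=0$ as well. Hence
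\begin{equation}\label{split}
E(0,c)=\bigoplus\nolimits_kE_k(c),\qquad E_k(c)\subset H_k,
\end{equation}
where $E_k(c)$ is continuous in $c$ and has constant dimension. We call a point $(c,\lambda)\in\Sigma_k$ \emph{marked} if $\lambda$ is an eigenvalue of $\cL_{k,c}$ on $E_k(c)$. By (G2), this means that the corresponding eigenvector belongs to $E_k(c)$. All points with $\lambda>0$ are marked.

\begin{lemma}\label{hart}
In the situation of {\rm(G3)}, if $(c,\lambda_1)$ is marked, then so is $(c,\lambda_3)$.
\end{lemma}
\begin{proof}
Suppose not. Let $E$ be the real tangent space at $u_{0,c}$. Let $\psi$ be the left eigenvector of $\cL_{k_3,c}$ for $\lambda_3$, extended by zero to the other $H_k$. By \eqref{split}, $\psi$ vanishes on $E$. The vectors $\xi_j:=\Ree e_j$, $j=1,2$, lie in $E$, and $q_0:=2\psi(N(\xi_1,\xi_2))\ne0$ by (G3).

Since there are no Jordan blocks, there is a projector $P$ onto $E$ commuting with $\cL_c$. Locally $\cM=\{u_{0,c}+W(X):X\in E\}$ with $PW(X)=X$. The flow on $\cM$ is
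$$
\dot X=\cL_cX+n(X),\qquad n:=PN(W,W),\qquad |n'(X)|\le C|X| .
$$
The functions $h:=\psi(W)$ and $q:=\psi(N(W,W))$ are of class $C^1$ and satisfy
$$
\tfrac d{dt}h(X)=\lambda_3h(X)+q(X),\qquad h'(0)=0,\qquad q'(X)=2\psi(N(X,\cdot))+o(|X|).
$$

Below $\eb$ is small, and $o(1)$ refers to $\eb\to0$, uniformly in large $T$. A contraction argument in exponentially weighted spaces gives solutions
$$
X_1(t)=\eb e^{\lambda_1t}(\xi_1+o(1)),\ \ t\ge0;\qquad X_2(t)=\eb e^{\lambda_2(t-T)}(\xi_2+o(1)),\ \ t\le T.
$$
Put $\chi(t):=e^{\lambda_1t+\lambda_2(t-T)}$. We look for a solution $X=X_1+X_2+Z$ on $[0,T]$. The defect $n(X_1+X_2)-n(X_1)-n(X_2)$ is $O(\eb^2\chi)$, and $\int_0^T(|X_1|+|X_2|)\,dt\le C\eb$. As $\cL_c|_E$ is diagonalizable, $\frac d{dt}-\cL_c+\lambda_3$ has a Green function bounded uniformly in $T$. Also $\max\chi$ is exponentially small in $T$. So the contraction principle, applied to $Z/\chi$, gives a solution with $|Z|\le C\eb^2T\chi$ for all large $T$.

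Let $K:=(h(X)-h(X_1)-h(X_2))/\chi$. At $t=0$ compare $X$ with $X_1$, and at $t=T$ compare it with $X_2$. Since $h'=o(1)$, we obtain
$$
|K(0)|+|K(T)|\le o(1)(\eb+\eb^2T).
$$
On the other hand,
$$
\dot K=\frac{q(X)-q(X_1)-q(X_2)}\chi=\eb^2(q_0+o(1))+O\big(\eb^2T(|X_1|+|X_2|+|Z|)\big).
$$
Thus $K(T)-K(0)=\eb^2T(q_0+o(1))$. Letting $T\to\infty$ and then $\eb\to0$, we get $q_0=0$, a contradiction.
\end{proof}

\begin{lemma}\label{fold}
If one point of a spectral curve in $\{|c|<c_0\}$ is marked, then all its points are marked.
\end{lemma}
\begin{proof}
The set of marked points is closed by continuity of $E_k$. It contains a neighbourhood of $(c_*,\lambda_*)$ in $\Sigma_k$ if $E_k(c_*)$ contains the whole root space of $\lambda_*$. By (G2) it remains to exclude one situation: $\lambda_*$ is double and $E_k(c_*)$ contains only its eigenvector $e$. Here $\lambda_*<0$, since positive eigenvalues belong to $E_k$ with their root spaces, and $0$ is an eigenvalue on $H_0$.

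We have $\partial_cD\ne0$ at this point. So for $c$ on one side of $c_*$, the double eigenvalue splits into a conjugate pair $\lambda_\pm(c)$ with
\begin{equation}\label{sqrt}
|\lambda_\pm(c)-\lambda_*|\asymp|c-c_*|^{1/2}.
\end{equation}
We consider only such $c$, and $c=c_*$. Exactly one of the two eigenvalues belongs to $E_k(c)$. By (G2), for some $0<\eta<|\lambda_*|/10$ the operator $\cL_c$ has no other spectrum in the strip $|\Ree z-\lambda_*|\le2\eta$. Let $P_c$ be the spectral projector of this strip.

Let $E$ be the real tangent space at $u_{0,c_*}$, and let $\Pi$ be the $L^2$-orthoprojector onto $E$. In the chart $\Pi$, the flow on $\cM$ is given by a $C^1$ vector field. Split $E=E^-\oplus E^+$ by the line $\Ree z=\lambda_*+\eta$. For small $\eb$ and $c$ close to $c_*$, the strong stable manifold theorem gives trajectories $u_{0,c}+w_c(t)\in\cM$, $t\ge0$, such that
$$
\|w_c\|_\eta:=\sup\nolimits_{t\ge0}e^{-(\lambda_*+\eta)t}\|w_c(t)\|_\Phi\le C\eb,\qquad \Pi w_c(0)\in\eb\Ree e+E^+ .
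$$
The difference $d:=w_c-w_{c_*}$ solves
$$
\Dt d=\cL_{c_*}d+(\cL_c-\cL_{c_*})w_c+N(w_c+w_{c_*},d).
$$
Since $N$ is bounded from $\Phi\times\Phi$ to $H^{-1/2}$, the exponential dichotomy of $\cL_{c_*}$, see \cite{Hen}, gives
$$
\|d\|_\eta\le C\|P^-d(0)\|_\Phi+C|c-c_*| .
$$
Here $P^-$ is the spectral projector for $\Ree z<\lambda_*+\eta$. The vector $d(0)$ differs by $O(|c-c_*|)$ from a short chord of $\cM$, and $P^-\Pi d(0)=0$. Therefore $\|P^-d(0)\|\le o(1)\|d(0)\|+C|c-c_*|$, and so $\|d\|_\eta\le C|c-c_*|$.

It follows that the vector
$$
\Theta_c:=P_cw_c(0)+\int_0^\infty e^{-t\cL_c}P_cN(w_c,w_c)\,dt
$$
satisfies $\Theta_c-\Theta_{c_*}=O(|c-c_*|)$ and $\Theta_{c_*}=\eb\Ree e+o(\eb)\ne0$. Moreover,
$$
w_c(t)=e^{t\cL_c}\Theta_c+O(e^{(\lambda_*-\eta)t}).
$$
For $c\ne c_*$, let $t\to\infty$ along multiples of $2\pi/|\operatorname{Im}\lambda_\pm|$. Then $e^{-t\Ree\lambda_\pm}w_c(t)\to\Theta_c$, so $\Theta_c$ is tangent to $\cM$ at $u_{0,c}$. Its $H_k$-component is thus an eigenvector of $\cL_cP_c$, for one of $\lambda_\pm(c)$. Both this vector and this operator are within $O(|c-c_*|)$ of their limits. Hence so is the eigenvalue, which contradicts \eqref{sqrt}.
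\end{proof}

For spectral curves $\gamma\subset\Sigma_k$ and $\gamma'\subset\Sigma_{k'}$ with $k\ne k'$, we write $\gamma\to\gamma'$ if there are $(c,\lambda)\in\gamma$ and $(c,\lambda')\in\gamma'$ such that $\lambda'>\lambda$ and $(c,\lambda'-\lambda)\in\Sigma_{k'-k}$.

\begin{corollary}\label{crit}
Let $F$ be generic. Suppose there is an infinite chain $\gamma_1\to\gamma_2\to\cdots$ of spectral curves in $\{|c|<c_0\}$, whose wave numbers belong to $\Z/L$ and tend to infinity. Suppose that $\gamma_1$ meets $\{\lambda>0\}$. Then no manifold $\cM$ as above exists.
\end{corollary}
Indeed, by Lemmas \ref{hart} and \ref{fold} all $\gamma_n$ are marked. (If $\lambda\ge0$ in a link, then $\lambda'>0$ is marked anyway.) So infinitely many terms in \eqref{split} are non-zero.

\section{Real spectrum: high frequencies}\label{s4}

For $\lambda<-k^2$ we replace $\lambda$ by the variable $m:=\sqrt{-\lambda-k^2}$. We set
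$$
\rho:=\frac km,\qquad G(c):=\frac12\int_0^\ell U_c\,dy,\qquad g:=m^{-r-3}e^{\rho G(c)},\qquad
\varphi(\rho):=\frac{\jmath(F)\,\rho\,(\rho^2-3)}{2^{r+4}(\rho^2+1)} .
$$
A wave $e^{imy}$ is amplified by the factor $e^{\rho G}$ on $[0,\ell]$, and it is reflected at the singularity of $F$ with a coefficient of order $m^{-r-3}$. The next lemma describes the competition between these effects.

\begin{lemma}\label{WKB}
Let $\eb,\rho_*>0$, and let $F_*\in\cX$ satisfy $G>0$ on $[-c_0,c_0]$. Let $F$ be near $F_*$, let $|c|\le c_0$ and $\eb\le\rho\le\rho_*\log m$, and let $m$ be large. Then \eqref{real} reduces, by elimination of unknowns, to one equation $az+b\bar z=0$, $z\in\C$, with
\begin{equation}\label{ab}
\begin{aligned}
a&=2\sinh\big(\ell(\tfrac c2-im)\big)+O(m^{-1/2}(1+g)),\\
b&=g\varphi(\rho)+O(m^{-1/2}(1+g)).
\end{aligned}
\end{equation}
The remainder bounds are uniform, and they also hold for the first derivatives in $(k,m,c)$. In particular, $D$ equals $|b|^2-|a|^2$ up to a smooth non-vanishing factor.
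\end{lemma}
\begin{proof}
We write $\tilde O$ for bounds valid up to a power of $\log m$. The characteristic polynomial of $A$ is $P(\mu)=(\mu^2-k^2)(\mu^2-c\mu+m^2)$. Its roots $\mu_{1,2}=\frac c2\pm im+O(m^{-1})$ and $\mu_{3,4}=\pm k$ are at mutual distances $\gtrsim m$. The right and left eigenvectors are $(1,\mu,*,*)^T$ and $(*,\mu^2,\mu,1)/P'(\mu)$. In this basis
$$
B_{ij}=ik\,(2\mu_i\mu_j-\mu_i^2-k^2)/P'(\mu_i)=\tilde O(1).
$$
In particular, up to $\tilde O(m^{-1})$ we have $B_{11}=-B_{22}=\rho/2$ and $B_{12}=\frac\rho2\,\frac{\rho^2-3}{\rho^2+1}$.

On $[0,\ell]$ we apply the usual recursive diagonalization \cite{Was}. It has the form $Y=TZ$ with $T=1+T_1+\dots+T_n$. Here $T_s=\tilde O(m^{-s})$ is off-diagonal and polynomial in $U,\dots,U^{(s-1)}$. The highest derivative enters $(T_s)_{ij}$ as $-U^{(s-1)}B_{ij}(\mu_i-\mu_j)^{-s}$. The system for $Z$ is diagonal up to $\tilde O(m^{-n})$, with entries $\mu_j+UB_{jj}+\tilde O(m^{-1})$.

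The propagators of $Z_1,Z_2$ are bounded by $e^{C\rho}$, which is at most a fixed power of $m$. We parametrize solutions by $p:=Z_1(0)$, $q:=Z_2(0)$, $Z_3(\ell)$ and $Z_4(0)$. If $n$ is large, then up to errors $O(m^{-r-4})$ times these parameters,
$$
Z_1(\ell)=e_+p,\qquad Z_2(\ell)=e_-q,\qquad Z_3(0)=Z_4(\ell)=0,
$$
where $e_\pm=\exp\big(\frac{c\ell}2\pm(im\ell+\rho G)+\tilde O(m^{-1})\big)$.

The first discontinuous derivative of $U$ is $U^{(r+2)}$, and its jump at $0$ is $-\jmath(F)$. Hence $T(0-)^{-1}T(0+)=1+\mathcal R+\tilde O(m^{-r-4})$, where $\mathcal R$ is off-diagonal and
$$
\mathcal R_{ij}=\jmath(F)B_{ij}(\mu_i-\mu_j)^{-r-3}.
$$
Complex conjugation interchanges the first two basis vectors and takes $T(0-)$ to $T(\ell-)$. So \eqref{real} says that $Z(\ell)$ is the conjugate of $T(0-)^{-1}T(0+)Z(0)$, with the first two components interchanged. The last two equations express $Z_3(\ell)$ and $Z_4(0)$ as $\tilde O(m^{-r-3})(|p|+|q|)$. Up to $\tilde O(m^{-r-4})(|p|+|q|)$, the first two become
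$$
e_+p=\bar q+\overline{\mathcal R_{21}p},\qquad e_-q=\bar p+\overline{\mathcal R_{12}q}.
$$
We solve the first one for $q$ and substitute. Since $|e_-|\le C$, we get
$$
(e_-\bar e_+-1)\bar p-\overline{\mathcal R_{12}}\,e_+p=\tilde O(m^{-1}(1+g))\,|p| ,
$$
where the right-hand side is $\R$-linear in $p$. Dividing by $e^{\ell(c/2-im)}$ and absorbing a unimodular factor into the unknown, we obtain \eqref{ab}.

If conjugates are treated as independent unknowns, every step is analytic in $(k,m,c)$. The estimates persist in a complex neighbourhood of radius $1/\log m$, where $g$ changes by a bounded factor. Cauchy's inequality now gives the bounds for derivatives.
\end{proof}

\section{Real spectrum: the Kolmogorov flow}\label{s5}

Here we study $F_0:=\sqrt3\sin y$, for which
$$
U=\sqrt3\,(\sin y-c\cos y)/(1+c^2),\qquad G=\sqrt3/(1+c^2).
$$
As in \cite{MS}, we expand $\Delta_k\phi$ in the exponentials $e^{ijy}$, $j\in\theta+\Z$. Then \eqref{OS} becomes a tridiagonal system. Its spectrum depends only on the diagonal entries $d_j$ and on the products $-p_j$ of opposite off-diagonal entries:
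$$
d_j=\lambda+k^2+j^2+icj,\qquad p_j=\frac{3k^2s_js_{j+1}}{4(1+c^2)},\qquad s_j:=1-\frac1{k^2+j^2}.
$$
For real $\theta$ we have $|p_j|\le C(k+k^2)$. Indices with $|d_j|^2\gg k+k^2$ can therefore be eliminated by convergent continued fractions.

Let $\cB$ be the set of real $(k,\lambda)$, $k>0$, with the following properties. For $c=0$, the number $\lambda$ is an eigenvalue for exactly two quasimomenta $\pm\theta$ modulo $1$, where $2\theta\notin\Z$. It is a simple eigenvalue for each of them. Its analytic continuation $\alpha(k,\theta,c)$ has non-zero derivatives in each of $k$, $\theta$, $c$.

The set $\cB$ is open. The coefficients are real functions of $(k,\theta,ic)$, so at $c=0$ the function $\alpha$ is real and $\partial_c\alpha$ is purely imaginary.

\begin{lemma}\label{bloch}
{\rm1)} If $\mu>0$ and $2\mu\notin\Z$, then $(k,-\mu^2)\in\cB$ for small $k$, locally uniformly in $\mu$.

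{\rm2)} If $2\mu\in\{1,2,\dots\}$ and $k$ is small, then $(k,-\mu^2+\tau k^2)\in\cB$ for $|\tau|\le\frac34$. For $\mu=0$ this holds with $-\frac34\le\tau\le\frac14$.

{\rm3)} Let $\rho_0\ge1$, let $n$ be a large integer and put $\theta_n:=n+\frac13$. There is a branch $\alpha(k,\theta_n,0)=-k^2-\theta_n^2+o(n)$, $0<k\le2\rho_0n$, whose graph lies in $\cB$. It tends to $-\theta_n^2$ as $k\to0$.
\end{lemma}
\begin{proof}
1) Up to sign, the quasimomentum must be close to $\mu$, and only the index $j=\theta$ survives the elimination. The relation $d_\theta+p_\theta/d_{\theta+1}+p_{\theta-1}/d_{\theta-1}=O(k^4)$ gives
$$
\alpha=-\theta^2-ic\theta-\sigma(\theta)k^2+O(|c|k^2+k^4),\qquad
\sigma(\theta):=\frac{8\theta^4-13\theta^2+23}{2(\theta^2-1)(4\theta^2-1)}\ne0 .
$$

2) Put $\theta=\mu+\vartheta$ and $\eta:=\lambda+\mu^2=\tau k^2$. Only small $\vartheta$ matter. We claim that, for $c=0$, real solutions $\vartheta$ have the size given in the table. We also claim that for complex $\vartheta,c$ of this size the rescaled dispersion relation converges, as $k\to0$, to the one shown.
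$$
\begin{array}{c|c|l}
\mu&\vartheta,\,c&\text{limit relation}\\ \hline
0&O(k)&\eta=-k^2-\vartheta^2-ic\vartheta+\dfrac{3k^2(k^2-7\vartheta^2-2ic\vartheta)}{2(k^2+\vartheta^2)}\\[2mm]
1/2&O(k)&(2\vartheta+ic)^2=27k^2\\[1mm]
1&O(k^2)&(2\vartheta+ic)(5\vartheta+ic)=(\eta+k^2)(\eta+\frac52k^2)\\[1mm]
\ge3/2&O(k^2)&\mu^2(2\vartheta+ic)^2=(\eta+\sigma(\mu)k^2)^2
\end{array}
$$

For $\mu=0$ we keep the index $\vartheta$. With $x_\pm:=\pm2\vartheta+k^2+\vartheta^2$, its two neighbours contribute
$$
\tfrac34k^2s_\vartheta\sum\nolimits_\pm x_\pm(1-2x_\pm\mp ic)
$$
up to terms of higher order. For $c=0$ and real $\vartheta$ this is $O(k^2)$, and both claims follow. At $c=0$ the limit is the classical eddy viscosity formula, see \cite{DF}.

For $\mu=\frac12$ we keep $\vartheta\pm\frac12$. The relation is $f_+f_-+p_{\vartheta-1/2}=0$, where
$$
f_\pm=d_{\vartheta\pm1/2}-\tfrac58k^2+o(k^2),\qquad p_{\vartheta-1/2}=\tfrac{27}4k^2+o(k^2).
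$$
At a real solution, its derivative in $\lambda$ is $f_++f_-+O(k^3)=2(\tau+\frac{57}8)k^2+o(k^2)\ne0$.

For $\mu=1$ we keep $\vartheta$ and $\vartheta\pm1$. The relation is
$$
d_\vartheta f_+f_-+p_\vartheta f_-+p_{\vartheta-1}f_+=0,\qquad f_\pm=d_{\vartheta\pm1}+O(k^2|x_\pm|).
$$
If $c=0$ and $|\vartheta|\gg k^2$, then after division by $f_+f_-$ all three terms are negative. If $\vartheta=O(k^2)$, then $d_\vartheta$, $p_\vartheta$, $p_{\vartheta-1}$ equal $-1$, $-\frac34x_+$, $-\frac34x_-$ to leading order. This gives the third line.

For $\mu\ge\frac32$ we keep $\vartheta\pm\mu$. The relation is $f_+f_-=O(k^6)$, where $f_\pm=d_{\vartheta\pm\mu}+(\sigma(\mu)-1)k^2+o(k^2)$. The right-hand side comes from the product of the $2\mu$ intermediate $p_j$. For integer $\mu$ we use here that $s_{\vartheta-1}s_\vartheta s_{\vartheta+1}$ is bounded. Note also that $\sigma(\mu)>\frac{17}{18}$.

In the stated range of $\tau$ and for $c=0$, each limit relation has exactly two real roots $\pm\vartheta\ne0$. At these roots the derivatives in $\vartheta$, $c$, $k$ are non-zero. So is the derivative in $\eta$, except for $\mu=\frac12$, which was treated separately. Only the $k$-derivative for $\mu=0$ needs a comment. With $x:=\vartheta^2/(k^2+\vartheta^2)$ we have $\tau\le\frac12-12x$. Hence $x\le\frac5{48}$ and $\partial\eta/\partial(k^2)=\frac12-12x^2>0$. The rescaled relations are analytic, so their derivatives converge too. This proves 2).

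3) Let first $k\le\eb n$ with a small $\eb$. For complex $\theta$ near $\theta_n$, small $c$ and $|\arg k|\le\pi/8$, the entry $d_\theta$ is at distance $\gtrsim n$ from the others, and $p_j=O(|k|^2)$. Hence
$$
\alpha=-k^2-\theta^2-ic\theta+O(|k|^2/n),
$$
and Cauchy's inequality controls the derivatives. Quasimomenta away from $\pm\theta_n$ are excluded by diagonal dominance.

For $\eb n\le k\le2\rho_0n$ we use the diagonalization from Lemma \ref{WKB}. Now $T$ is smooth and $2\pi$-periodic, and $U$ has zero mean. So two Floquet exponents equal $\frac c2\pm im+O(m^{-1/2})$ in $C^1$. The other two have real parts $\pm k+O(1)$. This gives the assertion.
\end{proof}

The unstable mode in all our resonances is provided by the next lemma.

\begin{lemma}\label{long}
There is a rational $\kappa_0\in(0,1)$, independent of $\Lambda$, with the following property. For $F$ near $F_0$ in $\cX$, for small $|c|$ and for $0<|\kappa|\le\kappa_0$, the function $D(\kappa,c,\cdot)$ has a simple zero $\lambda_u(\kappa,c)\asymp\kappa^2$. It is positive, analytic in $(\kappa,c)$ and continuous in $F$. For $F=F_0$ we have $\lambda_u(\kappa,0)=\frac12\kappa^2+o(\kappa^2)$.
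\end{lemma}
\begin{proof}
For $F=F_0$ and $c=0$, take the eigenvalue with $\vartheta=0$ in the first line of the table. The branch is even in $\vartheta$ and strictly decreasing in $\vartheta^2$ for $\vartheta=O(\kappa)$. So for small $\kappa$ this eigenvalue occurs for no other quasimomentum, and it is simple in the $2\ell$-periodic problem.

For general $F$, expand $\Delta_\kappa\phi$ in a Fourier series and divide the zeroth coefficient by $\kappa$. The operator becomes analytic up to $\kappa=0$, and its zeroth row is $O(\kappa^2)$. At $\kappa=0$ the eigenvalue $0$ is simple. Perturbation theory now applies uniformly on $|\kappa|\le\kappa_0$, and $\lambda_u/\kappa^2$ is continuous there. The eigenvalue is real, because it is simple and the operator commutes with $J$.
\end{proof}

For $F=F_0$, a \emph{track} is the graph in $\cB$ of a branch $\alpha(\cdot,\theta,0)$ with $\theta\in\Z/\Lambda$, taken over a compact interval. Starting from a point $(k,\lambda)$ of a track, draw the curve
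\begin{equation}\label{par}
\kappa\mapsto(k+\kappa,\lambda+\lambda_u(\kappa,0)).
\end{equation}
We say that there is a \emph{jump} to another track if this curve passes from one side of that track to the other while $\kappa$ runs over an interval in $\{0<|\kappa|\le\kappa_0\}$.

\begin{proposition}\label{skel}
Let $\rho_0:=2/\kappa_0$, and let $\Lambda$ be a large odd multiple of $3$. There is an infinite sequence of tracks, each connected with the next one by a jump. The first track meets $\{\lambda>0\}$. From some place on, the sequence consists of the tracks with quasimomenta $\theta_n,\theta_{n+1},\dots$ from Lemma \ref{bloch}, and the jumps start at $k=\rho_0n$, $\rho_0(n+1),\dots$
\end{proposition}
\begin{proof}
For $k=\rho_0n$ and $\kappa_0/4\le\kappa\le\kappa_0$,
\begin{equation}\label{hop}
\alpha(k-\kappa,\theta_{n+1},0)-\alpha(k,\theta_n,0)-\lambda_u(-\kappa,0)=2n(\rho_0\kappa-1)+o(n).
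\end{equation}
This changes sign when $n\ge n_0$, with $n_0$ independent of $\Lambda$. It remains to reach the track with quasimomentum $\theta_{n_0}$.

Locally in $\cB$ we may use $(k,\theta)$ as coordinates. The curve \eqref{par} is transversal to the lines $\theta=\mathrm{const}$ at $\kappa=0$. So it crosses both neighbouring tracks at $|\kappa|=O(1/\Lambda)$. Thus, for large $\Lambda$, any given compact path in $\cB$ can be followed by tracks and jumps.

If a curve \eqref{par} with $|\kappa|<\kappa_0$ leads from one point of $\cB$ to another, we can follow it as well. Indeed, $\partial_\kappa\lambda_u$ is not constant, so a small change of the starting point makes the curve transversal to the lines $\theta=\mathrm{const}$ at its end.

By part 1) of Lemma \ref{bloch}, the points $(k',-\mu^2)$ with $\frac j2<\mu<\frac{j+1}2$ and $k'$ small lie in one component $\cB_j$ of $\cB$. Take a segment from part 2) with $\mu=j/2$, and let $k'$ be sufficiently small depending on $k$. A curve \eqref{par} between the wave numbers $k$ and $k'$ raises $\tau$ by approximately $\frac12$. So one such curve leads from the end $\tau=-\frac34$ of the segment into $\cB_j$. For $j\ge1$, another one leads from $(k',-\mu^2+k^2/8)\in\cB_{j-1}$ to the segment. The segment for $j=0$ meets $\{\lambda>0\}$, and the track for $\theta_{n_0}$ lies in $\cB_{2n_0}$. Only finitely many paths and curves are used, so one large $\Lambda$ serves for all of them.
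\end{proof}

\section{Steady forcing: a counterexample}\label{s6}

We fix $\Lambda$ as in Proposition \ref{skel}. We then fix $c_0\le\delta/2$ and a neighbourhood of $F_0$ such that, for $|c|\le c_0$, Lemma \ref{long} applies, $G>0$ and $G''<0$. We may also assume that $\max|U_0|\ge1$, so that $2c_0\le R$. Put
$$
\mathcal S_\kappa(c,\lambda):=(c,\lambda+\lambda_u(\kappa,c)).
$$
Then $\gamma\to\gamma'$ whenever $\mathcal S_{k'-k}\gamma$ meets $\gamma'$ and $0<|k'-k|\le\kappa_0$.

Each point of a track is an isolated point of $\Sigma_k$, and a perturbation of $F$ opens it into a small closed curve. We formalize this as follows.

\begin{definition}
A \emph{tube} over a compact interval $K\subset(0,\infty)$ is a relatively open set in $K\times(-c_0,c_0)\times\R$, symmetric in $c$, together with complex $C^1$-functions $a,b$ of $(k,c,\lambda)$ on it, such that:

1) $D$ equals $|b|^2-|a|^2$ up to a non-vanishing $C^1$-factor, and where $a=b=0$ equation \eqref{real} has exactly two independent solutions;

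2) for $k\in K$ and $|\zeta|\le1$, the equation $a=\zeta b$ has exactly one solution $(c,\lambda)$; it is non-degenerate, and $\partial\lambda/\partial k\ne0$ along it.
\end{definition}

The \emph{oval} $\Omega_k:=\{|a|\le|b|\}$ is a point if $b$ vanishes at the zero of $a$. Otherwise $a/b$ maps it diffeomorphically onto the unit disc, and $\partial\Omega_k$ is a spectral curve. For generic $F$, only the second case occurs, by (G1). A \emph{jump} between tubes is defined as for tracks. Namely, for some $k$ and some interval of $k'$, the set $\mathcal S_{k'-k}\Omega_k$ lies strictly above $\Omega'_{k'}$ in the variable $\lambda$ at one end of the interval, and strictly below it at the other end.

\begin{lemma}\label{tubes}
Let $F_1\in\cX_{odd}$ be regular. Suppose it has a finite sequence of tubes connected by jumps, which persist and vary continuously under small changes of $F$. Then there are generic $F$ arbitrarily close to $F_1$ with the following property. Any oval of the first tube and any oval of the last tube, both with rational $k$, are connected by a finite chain $\partial\Omega\to\dots\to\partial\Omega'$ with rational wave numbers.
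\end{lemma}
\begin{proof}
For $F_1$ each oval is a point or a Jordan domain, and it is symmetric in $c$. So it meets the axis $c=0$ in a non-empty interval. For each jump take a point $z\in\Omega_k$ on the axis. By continuity there is $k'$ with $z':=\mathcal S_{k'-k}z\in\Omega'_{k'}$.

We perturb $F_1$ so that all these $z$ and $z'$ become interior points of the ovals. This means prescribing the sign of $D$ at those points where it vanishes. There \eqref{real} has one or two independent solutions. Their images under $M$ can be varied freely, so both signs of $D$ occur for nearby matrices $M$. By regularity, the required matrices are realized simultaneously by some $F_2$ close to $F_1$. At the same time we can keep $M(\kappa,0,\lambda_u(\kappa,0))$ fixed for the finitely many $\kappa=k'-k$ involved. These are different pairs, since the graph of $\lambda_u$ is a spectral curve crossing the whole strip and so cannot meet the boundary of an oval. Thus the values $\lambda_u(\kappa,0)$ do not change.

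Now the interiors of $\mathcal S_{k'-k}\Omega_k$ and $\Omega'_{k'}$ intersect for every jump. This remains true for a generic $F$ close to $F_2$, which we fix.

At the ends of the interval of $k'$ the two ovals are disjoint. So for some $k'$ the area of their intersection is positive and smaller than the area of each. This is an open condition on $(k,k')$, and it forces the boundaries to meet. Hence $\partial\Omega_k\to\partial\Omega'_{k'}$ for some rational $k,k'$.

Inside one tube, the maximum and the minimum of $\lambda$ on $\Omega_k$ move in the same direction, with speed bounded away from zero. On the other hand, $\lambda_u=O(\kappa^2)$. So for all small $\kappa\ne0$, uniformly in $k$, the ovals $\mathcal S_\kappa\Omega_k$ and $\Omega_{k+\kappa}$ overlap and neither contains the other. Hence $\partial\Omega_k\to\partial\Omega_{k+\kappa}$, and we can move between any two rational values of $k$.
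\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We construct the chain required in Corollary \ref{crit}.

{\it Step 1. From tracks to tubes.} Consider a track, with eigenfunction $\phi$ for the eigenvalue $\alpha$. For $F$ near $F_0$ and small $c$, the $2\ell$-periodic problem has a two-dimensional spectral subspace close to the span of $\phi$ and $J\phi$. We identify its $J$-real part with $\C$ by projecting $z\phi+J(z\phi)$ onto it. There $\cL_{k,c}-\lambda$ acts as $z\mapsto az+b\bar z$. For $F=F_0$ we have $a=\alpha-\lambda$ and $b=0$. Since $\partial_c\alpha$ is imaginary and non-zero, and $\partial_k\alpha\ne0$, we obtain a tube for all $F$ near $F_0$. Any finite number of tracks and jumps persists in this way.

For $n\ge n_1$ we use Lemma \ref{WKB} instead, with $F_*=F_0$, in the region
$$
|m-\theta_n|<1/(4\Lambda),\qquad n\le k\le2\rho_0n .
$$
Here $b$ is $C^1$-small, and $a$ is $C^1$-close to a function whose only zero $(c,m)=(0,\theta_n)$ is non-degenerate. So we have a tube, on whose ovals $\lambda=-k^2-\theta_n^2+o(n)$ and $\partial\lambda/\partial k=-2k+o(n)$. The jumps \eqref{hop} persist. The number $n_1$ is the same for all $F$ in a neighbourhood of $F_0$.

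Thus the whole sequence of Proposition \ref{skel} becomes a sequence of tubes for all $F$ near $F_0$. Since $r$ is even, Lemma \ref{reg} lets us fix a regular $F_1\in\cX_{odd}$ in this neighbourhood with $\jmath(F_1)\ne0$.

{\it Step 2. The last tube.} For $F_1$ the function $G$ is even, so $G'>0$ on $[-c_0,0)$. Choose $0<\rho_1<\rho_2$ and $0<c_1<c_0$ with
$$
G(-c_0)<\frac{r+3}{\rho_2}<\frac{r+3}{\rho_1}<G(-c_1).
$$
From now on we apply Lemma \ref{WKB} with $F_*=F_1$ and $\rho_*=\rho_2+1$, and we take $n$ large. Let $k_-$ be the value of $k$ for which $g=n^{-1/20}$ at $(c,m)=(0,\theta_n)$. Put $k_+:=\frac12(\rho_1+\rho_2)n\log n>k_-$. For $k\le k_-+1$ the function $b$ is still $C^1$-small, because $G(c)\le G(0)$. So the $n$th tube extends up to $k=k_-+1$. We discard all later tubes.

{\it Step 3. Two formulas.} Let $\rho\asymp\log m$, so that $|\varphi|\ge1$. Put $\beta:=g|\varphi|$ and $\mathcal D:=|b|^2-|a|^2$. By \eqref{ab}, $\mathcal D>0$ if $\beta$ is large. Where $\beta$ is bounded,
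\begin{equation}\label{DD}
\mathcal D=\beta^2-2\cosh c\ell+2\cos2m\ell+O(m^{-1/3})\quad\text{in }C^1 .
\end{equation}
In particular, at every zero of $\mathcal D$,
$$
\partial_c\mathcal D=2\rho G'\beta^2-2\ell\sinh c\ell+O(m^{-1/3}).
$$
This is positive if $G'\ge0$ and $c\le-\frac12m^{-1/4}$. On such an interval of $c$, the function $\mathcal D$ has at most one zero.

Now let $z\in\Sigma_k$ and $0<\kappa\le\kappa_0$. For the wave number $k+\kappa$, the point $\mathcal S_\kappa z$ has the coordinate $m'=m-\rho\kappa+O(\rho^2/m)$, and $\beta$ changes by a factor $1+O(\rho^2/m)$. Subtracting the two instances of \eqref{DD}, we find
\begin{equation}\label{shift}
\mathcal D(k+\kappa,\mathcal S_\kappa z)=4\sin(\ell\rho\kappa)\,\sin(2\ell m-\ell\rho\kappa)+O(m^{-1/3}).
\end{equation}

{\it Step 4. Short arcs.} Let $k_-\le k\le k_++1$ and $|m-\theta_n|\le n^{-1/10}$. Recall that $2\ell\theta_n\in2\pi\Z$. At $c=-c_0$ we have $\beta=o(1)$, so $\mathcal D<0$. At $c=-n^{-1/4}$ we have $\beta^2\ge\frac12n^{-1/10}$, while the other terms of \eqref{DD} add up to $O(n^{-1/5})$. So $\mathcal D>0$ there. The zeros in between form a graph over $m$, which is a spectral curve $\gamma_k$. For $k\le k_-+1$ it is a part of $\partial\Omega_k$.

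Fix a rational $\kappa\in[n^{-1/8},2n^{-1/8}]$. At $m=\theta_n\pm\frac12n^{-1/10}$ the main term of \eqref{shift} has opposite signs. Its modulus is at least $n^{-9/40}\gg n^{-1/3}$. So $\mathcal S_\kappa\gamma_k$ meets $\Sigma_{k+\kappa}$, at a point with $|m'-\theta_n|\le n^{-1/10}$. Thus $\gamma_k\to\gamma_{k+\kappa}$ for $k_-\le k\le k_+$. These conclusions rest on strict inequalities over a compact set. They therefore hold for all $F$ close to $F_1$.

{\it Step 5. Long curves.} Let $k\ge k_+$, and let $m$ run over the interval
$$
I_k:=\{m:\ \rho_1\log m\le k/m\le\rho_2\log m\}.
$$
Uniformly for $F$ near $F_1$, we have $G'>0$ on $[-c_0,-c_1]$. Also $\beta$ is small at $c=-c_0$ and large at $c=-c_1$. So the zeros of $\mathcal D$ in this range form a graph $\Gamma_k$ over $I_k$, which is a spectral curve. For $k\le k_++1$ it contains $\gamma_k$.

On the middle third of $I_k$, the ratio $\rho$ covers an interval of length $\asymp\log k$. On a unit interval of $m$ it changes by $o(1)$. So the middle third contains a unit interval on which $\sin(\ell\rho\kappa_0)\ge\frac12$. There \eqref{shift} with $\kappa=\kappa_0$ changes sign, and $m'\in I_{k+\kappa_0}$. Hence
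$$
\Gamma_k\to\Gamma_{k+\kappa_0}\quad\text{for all }k\ge k_+ .
$$

{\it Step 6. Conclusion.} Take a generic $F$ from Lemma \ref{tubes}, so close to $F_1$ that Steps 4 and 5 apply. Start with an oval of the first tube which meets $\{\lambda>0\}$ and has rational $k$. Lemma \ref{tubes} leads to an oval of the last tube with rational $k\in[k_-,k_-+1]$. Finitely many links of Step 4 lead on to a curve $\Gamma_k$. Step 5 continues the chain indefinitely, with the constant rational increment $\kappa_0$.

All wave numbers of this chain have a common denominator. Let $L$ be a multiple of it and of $\Lambda$. Corollary \ref{crit} now applies, and the rescaling from Section \ref{s2} finishes the proof.
\end{proof}

\section{Concluding remarks}\label{s7}

\subsection{What the proof uses} The argument takes place near the laminar equilibria $u_{v,c}$. It needs only that the manifold contains them and is tangent to their unstable directions. So no modification of \eqref{NS} away from the attractor can restore a $C^1$-smooth IM. Neither can a $C^1$-diffeomorphism of a neighbourhood of the attractor, which is the device that works for the one-dimensional problems in \cite{KZ1,KZ2}. It also makes no difference whether smoothness is understood in $H^1$ or in $L^2$. Indeed, near an equilibrium the manifold coincides with its image under the time-one map, which is smooth from $L^2$ to $H^1$ and has injective derivative.

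\subsection{What remains open} On a single level of the mean velocity the laminar flow is isolated among laminar flows. Lemma \ref{fold} then has no counterpart, while Lemma \ref{hart} alone only leads to slower modes. So the case $\langle u\rangle=0$ with a steady force needs a further idea. The same is true for Lipschitz manifolds, since \eqref{split} relies on the continuity of tangent spaces. The finite smoothness of the force enters only through the explicit reflection coefficient in Lemma \ref{WKB}. We expect that a $C^\infty$ example exists, but we have not proved this.

\end{document}
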